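\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Degenerate limits of classical Bernoulli free boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every variational solution of the one-phase Bernoulli problem in a disk which is positive almost everywhere and has gradient bounded by one is a uniform limit of classical solutions. This includes $|x_1x_2|$ and $\frac2m|\Re z^{m/2}|$ for all $m\ge3$, so limits of classical solutions can have degenerate free boundary points. The approximating solutions replace the singular free boundary by many small convex holes. We obtain the holes as force-free point singularities of maximal graphs, through a finite-dimensional min-max argument that needs neither symmetry nor nondegeneracy. As a consequence, a minimal graph and its mirror image can be locally desingularized even where they are tangent.
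\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
This paper concerns the one-phase Bernoulli problem for a continuous function $u\ge0$ in a planar domain,
\begin{equation}\label{bern}
\left\{
\begin{aligned}
\Delta u&=0 &&\text{in }\{u>0\}\\
|\nabla u|&=1 &&\text{on }\partial\{u>0\}.
\end{aligned}\right.
\end{equation}
One may think of $u$ as the stream function of a steady irrotational flow, and of the components of $\{u=0\}$ as hollow vortices. A solution is \emph{classical} if the free boundary $\partial\{u>0\}$ is locally a smooth curve with $\{u>0\}$ on exactly one side, and $u$ is smooth up to it.

Limits of classical solutions need not be classical. Following Kriventsov and Weiss \cite{KW}, we call a Lipschitz function $u\ge0$ a \emph{variational solution} if it is harmonic in $\{u>0\}$ and
\begin{equation}\label{var}
\int(|\nabla u|^2+\chi)\dv\xi-2\nabla u\cdot D\xi\,\nabla u=0
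\end{equation}
for all compactly supported smooth vector fields $\xi$, where $\chi$ is the characteristic function of $\{u>0\}$. With
\[
z=x_1+ix_2,\qquad Q=(2\partial_zu)^2,
\]
the identity \eqref{var} says that the form $\chi\,dz+\overline Q\,d\bar z$ is closed.

We say that a variational solution is \emph{two-sided} if $u>0$ almost everywhere. For such functions \eqref{var} means that $Q$ is holomorphic. Examples are $|v|$, for any harmonic function $v\not\equiv0$, and the positive multiples of $|\Re z^{m/2}|$ for integers $m\ge2$. A two-sided solution has the same slope $|Q|^{1/2}$ on both sides of its free boundary, but nothing in \eqref{var} relates this slope to the constant $1$ in \eqref{bern}. Where it vanishes, the free boundary point $x_0$ is \emph{degenerate}, meaning that $u(x_0+rx)/r\to0$ as $r\to0$.

The question we address is which two-sided solutions are limits of classical ones, and in particular whether such a limit can have a degenerate point.

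\subsection{Historical discussion}
Minimizers of the energy associated with \eqref{bern} grow linearly away from the free boundary, by the work of Alt and Caffarelli \cite{AC}. Kamburov and Wang \cite{KaW} proved the same for stable classical solutions. Neither class can therefore produce degenerate points in the limit, and in the stable theory $|x_1x_2|$ is discarded as a spurious solution; see the survey \cite{FR}.

For general critical points, Weiss \cite{W} split $\Delta u$ into a part carried by the regular free boundary, a part carried by two-sided points of positive slope, and a remainder carried by the degenerate points. Two decades later, Kriventsov and Weiss \cite{KW} showed that the remainder vanishes and that the free boundary is rectifiable in every dimension. They also proved \cite[Theorem 1.3]{KW} that a locally uniform limit of uniformly Lipschitz classical solutions is a variational solution whose slope is at most $1$ at almost every two-sided point.

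These are necessary conditions, and little is known in the opposite direction. The function $|x_2|$ is the limit of $(|x_2|-\varepsilon)_+$. It is also the blow-down of the double hairpin of Hauswirth, H\'elein, and Pacard \cite{HHP}, which by Jerison and Kamburov \cite{JK} models the necks of solutions with simply connected positive phase. As observed in \cite{KW}, each $\alpha|x_2|$ with $0<\alpha<1$ is the blow-down of one of the periodic rows of hollow vortices of Baker, Saffman, and Sheffield \cite{BSS}. The functions $|v|$ and $|\Re z^{m/2}|$ appear in \cite{KW} as examples of variational solutions. To our knowledge, it has remained open whether any of them that has a degenerate point is a limit of classical solutions.

\subsection{Statement of the main result}
We write $B_r$ for the disk of radius $r$ centered at the origin.

\begin{theorem}\label{thm}
Let $u$ be a two-sided solution in $B_1$ with $|\nabla u|\le1$. Then there are classical solutions $u_k$ of \eqref{bern} in $B_1$ such that $u_k\to u$ uniformly. Moreover $|\nabla u_k|<1$ in $\{u_k>0\}$, and $\{u_k=0\}$ is the intersection with $B_1$ of a finite union of disjoint compact convex sets with analytic boundaries.
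\end{theorem}

Together with the compactness theorem of \cite{KW}, this is a characterization. An almost everywhere positive function in a disk is a limit of classical solutions with $|\nabla u_k|\le1$ if and only if it is a variational solution with $|\nabla u|\le1$. Without the gradient bound we have the following local statement.

\begin{corollary}\label{cor}
Let $x_0$ be a free boundary point of a two-sided solution $u$. If $|Q(x_0)|<1$, and in particular if $x_0$ is degenerate, then $u$ is a uniform limit of classical solutions in a disk centered at $x_0$. If $|Q(x_0)|>1$, then $u$ is not a limit of uniformly Lipschitz classical solutions in any neighborhood of $x_0$.
\end{corollary}

Since $|\nabla u|^2=|Q|$ is continuous, the first assertion is Theorem~\ref{thm} after rescaling, and the second follows from the slope bound in \cite{KW}. Adding variables, we also see that for all $n\ge2$ and $m\ge3$ the function $\frac2m|\Re(x_1+ix_2)^{m/2}|$ is a limit of classical solutions in the unit ball of $\R^n$. The degenerate set of such a limit can thus have dimension $n-2$.

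We do not treat solutions whose zero set has positive measure, or genuinely higher-dimensional solutions. The borderline case $|Q(x_0)|=1$ of Corollary~\ref{cor} is covered only when $|Q|\le1$ near $x_0$.

\subsection{Analogy with minimal surfaces}
Traizet \cite{T} found a correspondence between solutions of \eqref{bern} with $|\nabla u|<1$ and minimal surfaces in $\R^3$ that are symmetric bigraphs. It takes the rows of \cite{BSS} to Scherk's singly periodic surfaces, which Kapouleas \cite{K} used to desingularize transversal intersections of minimal surfaces. Degenerate points of $|v|$ correspond to points where two sheets are tangent, and there the Scherk model is not available. Theorem~\ref{thm} nevertheless has the following counterpart.

\begin{theorem}\label{thm2}
Let $f\not\equiv0$ solve the minimal surface equation in a disk centered at $0\in\R^2$, with $f(0)=0$. Then there are a smaller concentric disk $B'$ and smooth, properly embedded minimal surfaces in $B'\times\R$ that converge as varifolds to the sum of the graphs of $f$ and $-f$.
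\end{theorem}

Our proofs take place on the Lorentzian side of this picture. A primitive of $\frac12(\chi\,dz+\overline Q\,d\bar z)$ collapses every hole to a point and turns $u$ into a maximal graph in Minkowski space. Maximal graphs that vanish at prescribed points minimize a strictly convex energy. The size and shape of the holes are then determined, and only their positions remain to be found. The free boundary condition becomes the requirement that no force acts on these points. We solve this finite-dimensional problem by a min-max argument in which each point sweeps out a path in the zero set of $u$.

Several ingredients are classical. The change of variables combines Calabi's duality between minimal and maximal graphs \cite{C} with the passage to the equation $\det D^2\psi=1$ and the Lewy transformation \cite{J,O}; for point singularities in these settings see \cite{FLS,GMM}. The energy estimate is a length-area argument for a quadratic differential \cite{St}. The critical points are located by a variant of Struwe's monotonicity trick \cite{Str}. A linear prototype of the whole phenomenon is the accumulation of equilibria of point charges on trajectories of quadratic differentials \cite{MR}.

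\subsection{Outline of the paper}
Section~\ref{sec:change} shows how force-free maximal graphs produce classical solutions. In Section~\ref{sec:sing} we describe the solution to be approximated. The pinned minimization problem is set up in Section~\ref{sec:setup}, and its energy is estimated from below in Section~\ref{sec:energy}. In Section~\ref{sec:balance} we find force-free configurations. Theorems~\ref{thm} and \ref{thm2} are proved in Sections~\ref{sec:proof} and \ref{sec:proof2}. Appendix~\ref{sec:app} contains the proofs of the two lemmas of Section~\ref{sec:sing}.

\section{Change of variables}\label{sec:change}

For $q\in\R^2$ with $|q|<1$ let
\[
W(q)=\sqrt{1-|q|^2},\qquad H(q)=\frac{I-q\otimes q}{W(q)},\qquad \Sigma(q)=W(q)I+\frac{q\otimes q}{W(q)}.
\]
The matrix $H(q)$ has eigenvalue $W$ in the direction of $q$ and eigenvalue $1/W$ in the orthogonal direction, and $\Sigma(q)$ is its cofactor matrix. A function $w(y)$ is \emph{maximal} in an open set if it is smooth there, $|\nabla w|<1$, and
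\[
\dv\frac{\nabla w}{W(\nabla w)}=0.
\]
Maximal functions are real analytic. Since $\dv\Sigma(\nabla w)=\dv(\nabla w/W)\,\nabla w$, the matrix $\Sigma(\nabla w)$ is then divergence free. Equivalently, the rows of $H(\nabla w)$ are closed forms. Locally we can therefore introduce a variable $x$ and a function $u$ by
\begin{equation}\label{xofy}
D_yx=I+H(\nabla w),\qquad u(x)=w(y).
\end{equation}
Then $\nabla u=\nabla w/(1+W)$, so that $|\nabla u|<1$. The matrix $D_xy$ has eigenvalue $\frac12(1+|\nabla u|^2)$ in the direction of $\nabla u$ and eigenvalue $\frac12(1-|\nabla u|^2)$ in the orthogonal direction. Regarding $y$ as a complex number, we get
\begin{equation}\label{yofx}
2\,dy=dz+\overline Q\,d\bar z,\qquad \nabla w=\frac{2\nabla u}{1+|\nabla u|^2}.
\end{equation}
Conversely, if $|\nabla u|<1$, $y$ satisfies the first relation in \eqref{yofx}, and $w(y)=u(x)$, then the second relation and \eqref{xofy} hold. From $(1+W)(1+1/W)=(1+W)^2/W$ we obtain, for any Lipschitz function $\varphi$, the pointwise identity
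\begin{equation}\label{flux}
\nabla_xu\cdot\nabla_x(\varphi\circ y)\,dx=\frac{\nabla w\cdot\nabla\varphi}{W(\nabla w)}\,dy
\end{equation}
between area forms. In particular $u$ is harmonic if and only if $w$ is maximal.

If $w$ is maximal in a punctured neighborhood of a point $p$, the \emph{force}
\[
F(p)=\int_{\partial B_r(p)}\Sigma(\nabla w)\,\nu
\]
does not depend on the small radius $r$. We say that $p$ is \emph{balanced} if $F(p)=0$. This means that the rows of $H(\nabla w)$ have no periods around $p$. The main result of this section is that balanced points open up into classical holes. We write $\partial\psi$ for the subdifferential.

\begin{proposition}\label{prop:open}
Let $O\subset\R^2$ be a simply connected domain and $S\subset O$ a finite set. Suppose that $w\in C(O)$ vanishes on $S$, is positive and maximal in $O\setminus S$, and that every point of $S$ is balanced. Then there is a locally convex function $\psi$ on $O$, smooth in $O\setminus S$, with $D^2\psi=H(\nabla w)$ there.

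Given any such $\psi$, assume that the sets
\[
\cL(y)=y+\partial\psi(y),\qquad y\in O,
\]
are pairwise disjoint. Then $\cL(O)$ is open, and the function defined by $u(x)=w(y)$ for $x\in\cL(y)$ is a classical solution of \eqref{bern} in $\cL(O)$. It satisfies $|\nabla u|<1$ in $\{u>0\}$, and its zero set consists of the compact convex sets $\cL(p)$, $p\in S$, which have analytic boundaries.
\end{proposition}

We also need a compactness property.

\begin{lemma}\label{lem:comp}
If maximal functions $w_k$ converge locally uniformly in an open set to a maximal function $w$, then $\nabla w_k\to\nabla w$ locally uniformly.
\end{lemma}

Both proofs use the proximal map \cite[Section 31]{R}. If $\psi$ is convex and continuous on the closure of a disk $B'$, let $\mathfrak p(x)$ be the point of $\overline{B'}$ that minimizes $\psi(y)+\frac12|y-x|^2$. Then $\mathfrak p$ is $1$-Lipschitz on $\R^2$, and for $y\in B'$ we have $\mathfrak p(x)=y$ if and only if $x\in y+\partial\psi(y)$.

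\begin{proof}[Proof of Proposition~\ref{prop:open}]
Since all points of $S$ are balanced, there is a vector field $V$ on $O\setminus S$ with $DV=H(\nabla w)$. As $H$ is positive definite,
\[
(V(a)-V(b))\cdot(a-b)\ge0
\]
whenever the segment $[a,b]$ lies in $O\setminus S$. By continuity this holds for all $a,b\notin S$ in any disk contained in $O$. Taking for $b$ the vertices of a small triangle around $p\in S$, we see that $V$ is bounded near $p$. The circulation of $V$ around $\partial B_r(p)$ is independent of $r$, because $DV$ is symmetric, and so it is zero. Hence $V=\nabla\psi$ for a locally Lipschitz function $\psi$ on $O$. This function is convex on segments that avoid $S$, and by continuity on all segments in $O$.

Now assume that the sets $\cL(y)$ are disjoint. For each disk $B'\Subset O$ we have $\cL(B')=\mathfrak p^{-1}(B')$. Thus $\cL(O)$ is open, and the inverse $y(x)$ of $\cL$ is continuous. So $u$ is continuous and vanishes exactly on the disjoint compact convex sets $C_p=\cL(p)$. Elsewhere \eqref{xofy} holds, so $u$ is harmonic with $|\nabla u|<1$.

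It remains to examine $\partial C_p$. The set $C_p$ is not a single point, since otherwise $u$ would extend harmonically across it with an interior minimum. Let $f$ map $\{|\zeta|>1\}$ conformally onto $\C\setminus C_p$ with $f(\infty)=\infty$. By Carath\'eodory's theorem, $f$ extends continuously to the unit circle. The function $u\circ f$ is positive and harmonic in a thin annulus and vanishes on the circle. By reflection and Hopf's lemma, $h=2\partial_\zeta(u\circ f)$ extends holomorphically across the circle and has no zeros on it.

By \eqref{yofx}, the continuous function $G=2\bar y-\bar z-2\bar p$ is holomorphic in $\{u>0\}$, with $G'=Q$. On $C_p$ we have $y=p$, and so $G=-\bar z$. Hence $g=G\circ f$ equals $-\bar f$ on the unit circle. There $f-g$ is real and $f+g$ is imaginary, so both $f$ and $g$ extend holomorphically across the circle by Schwarz reflection. Differentiating along the circle gives $|g'|=|f'|$ on it. Since $h^2=Q(f)f'^2=g'f'$, we conclude that
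\[
|f'|=|h|\neq0\quad\text{on }|\zeta|=1.
\]
A regular closed curve cannot lie in a line, so $C_p$ is not a segment. Therefore $\partial C_p$ is an analytic Jordan curve, $u$ is analytic up to it, and $|\nabla u|=|h/f'|=1$ on it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
It suffices to show that if $a_k\to a$, then $\nabla w_k(a_k)\to\nabla w(a)$ along a subsequence. On a small closed disk $\overline{B_r(a)}$ choose convex functions $\psi_k$ with $D^2\psi_k=H(\nabla w_k)$ and $\nabla\psi_k(a)=-a$. Their proximal maps $y_k$ satisfy $y_k(0)=a$, and so send $B_r$ into $B_r(a)$. On $B_r$ the functions $u_k=w_k\circ y_k$ are harmonic with $|\nabla u_k|<1$, and \eqref{yofx} holds.

Along a subsequence, $u_k\to u$ and $y_k\to y$ smoothly on compact subsets of $B_r$. The limits satisfy $u=w\circ y$ and the first relation in \eqref{yofx}. Since $y$ is $1$-Lipschitz, $|\nabla u(0)|\le|\nabla w(a)|<1$. So $Dy(0)$ is invertible, and $a_k=y_k(x_k)$ with $x_k\to0$. The second relation in \eqref{yofx} now gives the claim.
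\end{proof}

\section{The singular solution}\label{sec:sing}

If $u$ is two-sided, then so is $\lambda u$ for $\lambda>0$. Problem \eqref{bern} is invariant under the scaling $u\mapsto r^{-1}u(r\,\cdot)$, and $\lambda r^{-1}u(r\,\cdot)\to u$ uniformly in $B_1$ as $\lambda,r\uparrow1$. To prove Theorem~\ref{thm} we may therefore assume that
\[
|\nabla u|\le\lambda<1\quad\text{in }B_1,
\]
and it is enough to approximate $u$ in $B_r$ for a given $r<1$. We may also assume that $u$ vanishes somewhere in $B_r$, since otherwise it is already classical there. Then $Q\not\equiv0$. We fix radii
\[
r<r_2<r_1<R<1
\]
such that $Q$ has no zeros on $\partial B_R$, and set $B=B_R$ and $\Gamma=\{u=0\}\cap\overline B$.

Near a point where $Q\ne0$ we use the natural coordinate $s+it=\int\sqrt Q\,dz$. A \emph{leaf} is a maximal curve in $B\setminus\{Q=0\}$ along which $t$ is locally constant. Its \emph{length} is $\int|ds|$. We call a leaf \emph{regular} if its closure is an arc with both endpoints on $\partial B$ that is transversal to $\partial B$. A regular leaf on which $u$ has a zero is called \emph{crossing}. The next two lemmas are proved in Appendix~\ref{sec:app}.

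\begin{lemma}\label{lem:local}
In a natural coordinate $u$ depends locally only on $s$, and $|u_s|=1$ where $u>0$. If $u(x_0)=0$ and $Q$ vanishes to order $m\ge0$ at $x_0$, then $u=|\Re\tau^{(m+2)/2}|$ in a conformal coordinate $\tau$ centered at $x_0$.
\end{lemma}

\begin{lemma}\label{lem:leaves}
The leaves have the following properties.
\begin{itemize}
\item[(a)] All but finitely many leaves are regular.
\item[(b)] Each regular leaf has a neighborhood, called a strip, which is a union of regular leaves and is mapped by a natural coordinate conformally onto a set $\{|t|<t_0,\ s_-(t)<s<s_+(t)\}$ with smooth $s_\pm$. Within a strip, the closures of the leaves depend continuously on $t$.
\item[(c)] A regular leaf with endpoints $a,b$ has length $u(a)+u(b)$ if it is crossing, and length $|u(a)-u(b)|$ otherwise.
\item[(d)] Crossing leaves exist. For each crossing leaf $\ell$ there is a path in $\Gamma$ whose endpoints lie on $\partial B$, one in each of the two components of $\overline B\setminus\overline\ell$.
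\end{itemize}
\end{lemma}

We now pass to the variable $y$. Define
\[
\Phi(z)=\frac12\Bigl(z+\overline{\int_0^zQ}\,\Bigr),\qquad D=\Phi(B),\qquad D_i=\Phi(B_{r_i}),\qquad K=\Phi(\Gamma),\qquad w_*=u\circ\Phi^{-1}.
\]
Since $|Q|\le\lambda^2$ and $B_1$ is convex, $\Phi$ is a smooth bi-Lipschitz map of $B_1$ onto its image. By Section~\ref{sec:change}, the function $w_*$ is maximal in $D\setminus K$, and there
\begin{equation}\label{star}
|\nabla w_*|\le\theta:=\frac{2\lambda}{1+\lambda^2}<1,\qquad D\Phi^{-1}=I+H(\nabla w_*).
\end{equation}

Choose a sequence which is dense in the set of zeros of $u$ lying on crossing leaves. Let $\ell_j\subset\overline D$ be the image under $\Phi$ of the closure of the leaf through the $j$-th point. By Lemma~\ref{lem:leaves}(d) there are paths $\gamma_j\colon[0,1]\to K$ and functions $\pi_j\in C(\overline D)$ such that
\begin{equation}\label{paths}
\gamma_j(0),\gamma_j(1)\in\partial D,\qquad \pi_j(\gamma_j(0))<0<\pi_j(\gamma_j(1)),\qquad \{\pi_j=0\}=\ell_j.
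\end{equation}
Indeed, $\pi_j$ can be taken to be the distance to $\ell_j$, with opposite signs on the two sides.

\section{Setting up the problem}\label{sec:setup}

Let $d(a,b)$ be the infimum of the lengths of paths in $D$ from $a$ to $b$. It is comparable to $|a-b|$, and so extends continuously to $\overline D\times\overline D$. A locally Lipschitz function on $D$ satisfies $|\nabla w|\le1$ almost everywhere exactly when it is $1$-Lipschitz for $d$.

Fix $\kappa>0$ with $\theta':=\theta+\kappa<1$, and let
\[
U=\{y\in\overline D:\ w_*(y)\le\kappa\dist(y,\partial D)\},\qquad
U_0=\{y\in D:\ w_*(y)<\kappa\dist(y,\partial D)\}.
\]
The set $U$ is compact and contains $K$, and $U_0$ is open. From \eqref{star} we get
\begin{equation}\label{space}
w_*(b)\le w_*(p)+\theta\,d(b,p)\le\theta'\,d(b,p)\qquad\text{for }b\in\partial D,\ p\in U.
\end{equation}
Let $\cS$ be the space of nonempty compact subsets of $U$, which is compact for the Hausdorff distance. For $S\in\cS$ define
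\[
\cA(S)=\{w\in\operatorname{Lip}(\overline D):\ |\nabla w|\le1\text{ a.e.},\ w=w_*\text{ on }\partial D,\ w=0\text{ on }S\}.
\]
With $L(q)=1-\sqrt{1-|q|^2}$ and $\rho(y)=\dist(y,U\cup\overline{D_1})$, we consider the functionals
\[
A(w)=\int_DL(\nabla w),\qquad \Pi(w)=\int_D\rho\,(w-w_*)^2.
\]
The penalty $\Pi$ does not affect the equation in $U_0\cup D_1$. Its only role is to let us recognize $w_*$ at the end.

\begin{proposition}\label{prop:min}
For $S\in\cS$ and $\eta\in[0,1]$, the functional $A+\eta\Pi$ has a unique minimizer $w=w_{S,\eta}$ in $\cA(S)$. Let $E(S,\eta)$ be the minimum value.
\begin{itemize}
\item[(i)] Both $E(S,\eta)$ and $w_{S,\eta}\in C(\overline D)$ depend continuously on $(S,\eta)$.
\item[(ii)] In $D\setminus S$ the function $w$ is $C^2$, satisfies $|\nabla w|<1$, and solves
\begin{equation}\label{EL}
\dv\frac{\nabla w}{W(\nabla w)}=2\eta\rho\,(w-w_*).
\end{equation}
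\item[(iii)] If $S$ is finite, then $w>0$ in $D\setminus S$ and $\int_DW(\nabla w)^{-1}\le C$, with $C$ independent of $S$ and $\eta$.
\end{itemize}
\end{proposition}

The regularity in (ii) comes from a theorem of Bartnik and Simon \cite[Theorem 4.1 and Corollary 4.2]{BS}, which we use in the following form.

\begin{theorem}[Bartnik--Simon]\label{thm:BS}
Let $\Omega$ be a bounded domain and $h\in L^\infty(\Omega)$. Suppose that $w$ minimizes $\int_\Omega(L(\nabla w)+hw)$ among the locally Lipschitz functions in $C(\overline\Omega)$ that have gradient bounded by $1$ and the same boundary values. Suppose also that $|w(a)-w(b)|<|a-b|$ whenever $a,b\in\partial\Omega$ are distinct and the open segment between them lies in $\Omega$. Then $w\in C^1(\Omega)\cap W^{2,2}_{\rm loc}(\Omega)$, $|\nabla w|<1$ in $\Omega$, and $\dv(\nabla w/W(\nabla w))=h$ weakly.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:min}]
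By \eqref{space}, the function
\[
v_S=\min(w_*,\theta'd(\cdot,S))
\]
belongs to $\cA(S)$. The set $\cA(S)$ is convex and compact in $C(\overline D)$, and $A$ is lower semicontinuous and strictly convex on it. So there is a unique minimizer $w$. Since $w_*\ge0$, the function $|w|$ is also a minimizer, and therefore $w\ge0$.

\medskip\noindent
\textbf{Proof of (i).} Let $(S_k,\eta_k)\to(S,\eta)$ and put $v_k=\min(w,d(\cdot,S_k))$. By \eqref{space}, $v_k\in\cA(S_k)$. Since $w\le d(\cdot,S)$, we have $v_k\to w$ uniformly. We claim that
\[
\limsup_{k\to\infty}L(\nabla v_k)\le L(\nabla w)\quad\text{a.e. in }D.
\]
At each point of $S\cup\{w<d(\cdot,S)\}$ we have $v_k=w$ for large $k$, and $\nabla v_k=\nabla w$ almost everywhere on $\{v_k=w\}$. Almost everywhere on the rest of $D$ we have $|\nabla w|=|\nabla d(\cdot,S)|=1$, so $L(\nabla w)$ takes its largest possible value $1$. This proves the claim. Since $L$ is bounded, Fatou's lemma gives $\limsup E(S_k,\eta_k)\le E(S,\eta)$.

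Any uniform limit point $\tilde w$ of $w_{S_k,\eta_k}$ lies in $\cA(S)$. By lower semicontinuity and the inequality just proved, $\tilde w$ is a minimizer and the energies converge to $E(S,\eta)$. By uniqueness $\tilde w=w$.

\medskip\noindent
\textbf{Proof of (ii).} Let $h=2\eta\rho(w-w_*)$. As $A$ is convex and $\Pi$ is differentiable, $w$ also minimizes $v\mapsto A(v)+\int_Dhv$ in $\cA(S)$. We apply Theorem~\ref{thm:BS} in each component of $D\setminus S$. Consider an open segment in $D$ with endpoints $a,b\in\partial D\cup S$, so that $d(a,b)=|a-b|$. If both endpoints are in $S$, then $w(a)=w(b)$. If both are on $\partial D$, then $|w(a)-w(b)|\le\theta|a-b|$. In the remaining case \eqref{space} gives $|w(a)-w(b)|\le\theta'|a-b|$. So the theorem applies. Since $h$ is Lipschitz, elliptic regularity gives $w\in C^2(D\setminus S)$.

\medskip\noindent
\textbf{Proof of (iii).} The set $D\setminus S$ is connected, $w\not\equiv0$, and the right-hand side of \eqref{EL} is at most $2\eta\rho w$. The strong maximum principle gives $w>0$ in $D\setminus S$.

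Comparing $w$ with $w+t(v_S-w)$ for $0<t\le1$, we find
\[
\int_D\frac{L(\nabla w+t(\nabla v_S-\nabla w))-L(\nabla w)}{t}\ge-C,
\]
where $C$ accounts for the change in $\Pi$. By convexity the integrand is at most $1$, and as $t\downarrow0$ it decreases to
\[
\frac{\nabla w\cdot(\nabla v_S-\nabla w)}{W(\nabla w)}\le-\frac{|\nabla w|\,(|\nabla w|-\theta')}{W(\nabla w)}\le C'-\frac{c'}{W(\nabla w)},
\]
with $c',C'>0$ depending only on $\theta'$. Monotone convergence gives the bound.
\end{proof}

\section{Estimate of the energy}\label{sec:energy}

Let $c=A(w_*)$. If $S\subset K$, then $w_*$ belongs to $\cA(S)$ and $\Pi(w_*)=0$, so
\begin{equation}\label{upper}
E(S,\eta)\le c\qquad\text{for all }\eta\in[0,1].
\end{equation}
In the other direction, a set that meets many of the arcs $\ell_j$ has energy almost $c$, no matter where along the arcs it meets them.

\begin{proposition}\label{prop:lower}
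The numbers
\[
m_N=\min\{E(S,0):\ S\in\cS,\ S\cap\ell_j\ne\emptyset\text{ for }j=1,\dots,N\}
\]
satisfy $m_N\le c$ and $m_N\to c$ as $N\to\infty$.
\end{proposition}

\begin{proof}
The minimum is attained, at some $S_N$, by Proposition~\ref{prop:min}(i). The sequence $m_N$ is nondecreasing, and it is at most $c$ because $K$ meets every $\ell_j$. Let $S$ be a limit point of $S_N$. Then $E(S,0)=\lim m_N$, and $S$ meets every $\ell_j$. By Lemma~\ref{lem:leaves}(b) and the choice of the $\ell_j$, the compact set $\Phi^{-1}(S)$ meets the closure of every crossing leaf.

Let $w=w_{S,0}$ and $v=w\circ\Phi$. Since $L$ is convex and even,
\[
L(q')-L(q)\ge\frac{|q\cdot q'|-|q|^2}{W(q)}\qquad\text{for }|q|<1,\ |q'|\le1.
\]
We take $q=\nabla w_*$ and $q'=\nabla w$, integrate, and use \eqref{flux} to get
\begin{equation}\label{calib}
E(S,0)-c\ge\int_B\bigl(|\nabla u\cdot\nabla v|-|\nabla u|^2\bigr)\,dx.
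\end{equation}
By conformal invariance and Lemma~\ref{lem:local}, the integrand is $(|v_s|-1)\,ds\,dt$ in any strip.

Consider a regular leaf $\ell$ with endpoints $a,b$, and recall that $v=u$ on $\partial B$. We always have $\int_\ell|v_s|\,ds\ge|u(a)-u(b)|$. If $\ell$ is crossing, then $v$ vanishes somewhere on $\overline\ell$, and so $\int_\ell|v_s|\,ds\ge u(a)+u(b)$. In both cases Lemma~\ref{lem:leaves}(c) gives
\[
\int_\ell(|v_s|-1)\,ds\ge0.
\]
By Lemma~\ref{lem:leaves}(a) and (b), countably many strips cover $B$ up to a null set. Removing from each strip all the previous ones, we obtain disjoint measurable unions of whole leaves. Fubini's theorem in each of them shows that the right-hand side of \eqref{calib} is nonnegative.
\end{proof}

\section{Balancing the forces}\label{sec:balance}

By \eqref{EL}, the function $w_{S,\eta}$ is maximal in $U_0\setminus S$. If $S$ is finite, the force on each point of $S\cap U_0$ is therefore defined. The main result of this section is that all these forces can be made to vanish while $\Pi$ is kept small.

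\begin{proposition}\label{prop:balance}
Let $N\ge1$ and $\delta>c-m_N$. Then there are $\eta\in[0,1]$ and a set $S\in\cS$ with at most $N$ points such that every point of $S\cap U_0$ is balanced for $w_{S,\eta}$, and
\[
\Pi(w_{S,\eta})\le\delta.
\]
\end{proposition}

\begin{proof}
Suppose that there is no such pair. For $P=(P_1,\dots,P_N)\in U^N$ we write $w_{P,\eta}$ and $E(P,\eta)$ for the objects associated with the set $\{P_1,\dots,P_N\}$. The points are allowed to coincide. We will lower $\eta$ from $1$ to $0$ and move the points at the same time, in such a way that the energy decreases at rate $\delta$.

\medskip\noindent
\textbf{Step 1.} For each $(P,\eta)\in U^N\times[0,1]$ there is $\xi\in C_c^\infty(U_0;\R^2)$ such that
\begin{equation}\label{descent}
P_1,\dots,P_N\notin\supp D\xi,\qquad \Pi(w_{P,\eta})+\int_D\Sigma(\nabla w_{P,\eta}):D\xi>\delta.
\end{equation}
If $\Pi(w_{P,\eta})>\delta$ we take $\xi=0$. Otherwise some $p=P_j\in U_0$ has $F(p)\ne0$. We take $\xi$ equal to a constant $e$ near $p$, and supported in a small disk containing none of the $P_i$ that differ from $p$. Since $\Sigma(\nabla w_{P,\eta})$ is divergence free, the integral in \eqref{descent} equals $-e\cdot F(p)$, and we choose $e$ to make it larger than $\delta$.

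For a fixed $\xi$, the conditions \eqref{descent} define an open set of pairs $(P,\eta)$, by Proposition~\ref{prop:min}(i) and Lemma~\ref{lem:comp}. By compactness there are finitely many fields $\xi_i$ and a Lipschitz partition of unity $\lambda_i$ on $U^N\times[0,1]$ such that \eqref{descent} holds for $\xi_i$ on $\supp\lambda_i$. We extend the $\lambda_i$ to bounded Lipschitz functions on $\R^{2N}\times[0,1]$.

\medskip\noindent
\textbf{Step 2.} For $0\le t\le1$ we solve the system
\[
\dot P_j=X_t(P_j),\quad j=1,\dots,N,\qquad\text{where}\quad X_t=\sum_i\lambda_i(P(t),1-t)\,\xi_i .
\]
The solution depends continuously on $P(0)$. Since the $\xi_i$ are compactly supported in $U_0$, the set $U^N$ is invariant, and points of $\partial D$ do not move. We claim that
\begin{equation}\label{drop}
E(P(1),0)\le E(P(0),1)-\delta\qquad\text{for }P(0)\in U^N.
\end{equation}
The function $e(t)=E(P(t),1-t)$ is continuous. So it suffices to bound its upper right derivative by $-\delta$ at each $t_0<1$.

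Let $w=w_{P(t_0),1-t_0}$, and let $\Theta_t$ be the flow of $X_t$ with $\Theta_{t_0}=\mathrm{id}$, so that $\Theta_t(P_j(t_0))=P_j(t)$. For $t$ near $t_0$, only indices $i$ with $(P(t_0),1-t_0)\in\supp\lambda_i$ contribute to $X_t$. By \eqref{descent}, the union of the corresponding sets $\supp D\xi_i$ has a compact neighborhood $Z\subset U_0$ that contains none of the points $P_j(t_0)$. For $t$ near $t_0$ we have $D\Theta_t=I$ outside $Z$, while
\[
D\Theta_t=I+(t-t_0)DX_{t_0}+o(t-t_0)
\]
uniformly. Since $\max_Z|\nabla w|<1$, the function $v_t=w\circ\Theta_t^{-1}$ is admissible for the configuration $P(t)$. It agrees with $w$ outside $U_0$, so $\Pi(v_t)=\Pi(w)$. Changing variables and using $\int\dv X_{t_0}=0$, we find
\[
\frac{d}{dt}\Big|_{t=t_0}A(v_t)=\int_D\Bigl(L(\nabla w)\dv X_{t_0}-\frac{\nabla w\otimes\nabla w}{W(\nabla w)}:DX_{t_0}\Bigr)=-\int_D\Sigma(\nabla w):DX_{t_0}.
\]
Therefore, as $t\downarrow t_0$,
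\[
e(t)\le A(v_t)+(1-t)\Pi(w)=e(t_0)-(t-t_0)\Bigl(\Pi(w)+\int_D\Sigma(\nabla w):DX_{t_0}\Bigr)+o(t-t_0).
\]
The quantity in large parentheses is a convex combination of expressions of the form \eqref{descent}, so it exceeds $\delta$. This proves \eqref{drop}.

\medskip\noindent
\textbf{Step 3.} For $\sigma\in[0,1]^N$, let $P(t;\sigma)$ be the solution with $P_j(0;\sigma)=\gamma_j(\sigma_j)$. These initial points lie in $K$, so \eqref{upper} and \eqref{drop} give
\[
E(P(1;\sigma),0)\le c-\delta<m_N\qquad\text{for all }\sigma.
\]
The endpoints of $\gamma_j$ lie on $\partial D$ and do not move. By \eqref{paths}, the continuous function $\sigma\mapsto\pi_j(P_j(1;\sigma))$ is thus negative on the face $\sigma_j=0$ and positive on the face $\sigma_j=1$. By the Poincar\'e--Miranda theorem these $N$ functions have a common zero $\sigma$. Then $P_j(1;\sigma)\in\ell_j$ for every $j$, and so $E(P(1;\sigma),0)\ge m_N$. This is a contradiction.
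\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{sec:proof}

We apply Proposition~\ref{prop:balance} with $\delta_N=c-m_N+1/N$, which tends to zero by Proposition~\ref{prop:lower}. This gives finite sets $S_N$, numbers $\eta_N$, and functions $w_N=w_{S_N,\eta_N}$ with $\Pi(w_N)\to0$. We show that $w_N\to w_*$, and then check that the change of variables of Proposition~\ref{prop:open} is injective.

\subsection{Identifying the limit}
After passing to a subsequence, $(S_N,\eta_N)\to(S,\eta)$. By Proposition~\ref{prop:min}(i), $w_N$ converges uniformly to $w=w_{S,\eta}$, and $\Pi(w)=0$. Hence $w=w_*$ wherever $\rho>0$, and the right-hand side of \eqref{EL} vanishes identically. So $w$ is maximal, and hence analytic, in $D\setminus S$.

Let $V$ be a component of $D\setminus K$. By the maximum principle there is $b\in\partial V\cap\partial D$ with $w_*(b)>0$. Then $b\notin U\cup\overline{D_1}$, so $\rho(b)>0$. It follows that the open set
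\[
V'=\{y\in V:\ w=w_*\text{ near }y\}
\]
is not empty. If $y\in V$ is a limit point of $V'$, then $w(y)=w_*(y)>0$, so $y\notin S$. Both functions are analytic near $y$, and therefore $y\in V'$. Thus $V'=V$. Since $D\setminus K$ is dense in $\overline D$, we conclude that
\begin{equation}\label{conv}
w_N\to w_*\quad\text{uniformly on }\overline D.
\end{equation}

In particular $\max_{S_N}w_*\to0$. As $\overline{D_1}$ is a compact subset of $D$, this gives $S_N\cap D_1\subset U_0$ for large $N$. So all points of $S_N\cap D_1$ are balanced. By Proposition~\ref{prop:min}, $w_N$ is positive and maximal in $D_1\setminus S_N$. Proposition~\ref{prop:open} now provides locally convex functions $\psi_N$ on $D_1$ with $D^2\psi_N=H(\nabla w_N)$ away from $S_N$.

\subsection{Convergence of the change of variables}
We claim that
\begin{equation}\label{L1}
H(\nabla w_N)\to H(\nabla w_*)\quad\text{in }L^1_{\rm loc}(D_1).
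\end{equation}
By \eqref{conv} and Lemma~\ref{lem:comp}, the convergence is uniform on compact subsets of $D_1\setminus K$. It remains to exclude concentration on $K$.

Let $0\le\varphi\in C_c^\infty(D_1)$ and $\varepsilon,\varepsilon'>0$. The function $\varphi\min((w_N-\varepsilon')_+,\varepsilon)$ has compact support in $D_1\setminus S_N$, so we may use it to test the equation for $w_N$. Letting $\varepsilon'\to0$ and using Proposition~\ref{prop:min}(iii), we obtain
\[
\int_{\{w_N<\varepsilon\}}\varphi\,\frac{|\nabla w_N|^2}{W(\nabla w_N)}\le\varepsilon\int_{D_1}\frac{|\nabla\varphi|}{W(\nabla w_N)}\le C_\varphi\,\varepsilon.
\]
The matrix $H(q)$ is positive, with trace $2W+|q|^2/W$. Also $\{w_*<\varepsilon/2\}\subset\{w_N<\varepsilon\}$ for large $N$. Hence
\[
\limsup_{N\to\infty}\int_{\{w_*<\varepsilon/2\}}\varphi\operatorname{tr}H(\nabla w_N)\le C_\varphi\bigl(\varepsilon+|\{w_*<\varepsilon/2\}|\bigr).
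\]
The right-hand side tends to zero with $\varepsilon$, because $K$ has measure zero. This proves \eqref{L1}.

For each $N$ the gradient $\nabla\psi_N$ is locally bounded and $S_N$ is finite, so $D^2\psi_N=H(\nabla w_N)$ holds in the sense of distributions in $D_1$. By \eqref{star} there is a smooth function $\psi_*$ with $\nabla\psi_*(y)=\Phi^{-1}(y)-y$ and $D^2\psi_*=H(\nabla w_*)$. After adding affine functions to $\psi_N$, \eqref{L1} and the Poincar\'e inequality give $\psi_N\to\psi_*$ in $W^{2,1}_{\rm loc}(D_1)$. By local convexity the convergence is locally uniform. Since $\psi_*$ is $C^1$, the subdifferentials also converge locally uniformly \cite[Theorem 24.5]{R}. In terms of $\cL_N(y)=y+\partial\psi_N(y)$, this reads
\begin{equation}\label{close}
\varepsilon_N:=\sup\bigl\{|x-\Phi^{-1}(y)|:\ y\in\overline{D_2},\ x\in\cL_N(y)\bigr\}\to0.
\end{equation}

\subsection{Avoiding overlaps}
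Suppose that $x\in\cL_N(a)\cap\cL_N(b)$ with $a,b\in\overline{D_2}$. By \eqref{close}, $|\Phi^{-1}(a)-\Phi^{-1}(b)|\le2\varepsilon_N$. For large $N$ the points $a$ and $b$ therefore lie in a common disk contained in $D_1$, where $\partial\psi_N$ is monotone. This gives
\[
0\le\bigl((x-a)-(x-b)\bigr)\cdot(a-b)=-|a-b|^2,
\]
so $a=b$. Proposition~\ref{prop:open}, applied with $O=D_2$, yields a classical solution $u_N$ in the open set $\cL_N(D_2)$.

This set contains $B_r$ for large $N$. Indeed, $\cL_N(\overline{D_2})$ is compact, and by \eqref{close} the set $\cL_N(\partial D_2)$ does not meet $B_r$. So $\cL_N(D_2)\cap B_r$ is both open and closed in $B_r$. It is not empty, because it contains $\cL_N(\Phi(0))$.

Finally, if $x\in B_r$ and $x\in\cL_N(y)$ with $y\in D_2$, then
\[
|u_N(x)-u(x)|\le|w_N(y)-w_*(y)|+|u(\Phi^{-1}(y))-u(x)|\le\|w_N-w_*\|_{L^\infty(D)}+\varepsilon_N.
\]
Thus $u_N\to u$ uniformly in $B_r$. The gradient bound and the description of the zero set are part of Proposition~\ref{prop:open}. By the reduction at the beginning of Section~\ref{sec:sing}, Theorem~\ref{thm} follows. \qed

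\section{Proof of Theorem~\ref{thm2}}\label{sec:proof2}

We use a local form of Traizet's correspondence \cite{T}. Write $f=f(Y)$. The equation
\[
D_Yx=I+\frac{I+\nabla f\otimes\nabla f}{\sqrt{1+|\nabla f|^2}},\qquad x(0)=0,
\]
defines isothermal coordinates on the graph of $f$ near the origin \cite[Section 4]{O}. Hence $v(x)=f(Y(x))$ is harmonic near a closed disk $\overline{B_r}$. A computation as in Section~\ref{sec:change} gives
\[
\nabla v=\frac{\nabla f}{1+\sqrt{1+|\nabla f|^2}},\qquad 2\,dY=dz-\overline Q\,d\bar z,\qquad Q=(2\partial_zv)^2.
\]
So $u=|v|$ is a two-sided solution with $|\nabla u|<1$. Let $u_k\to u$ be the classical solutions in $B_r$ given by Theorem~\ref{thm}, with associated functions $\chi_k$ and $Q_k$. By \eqref{var} there are Lipschitz maps $Y_k$ on $B_r$ with
\[
2\,dY_k=(2-\chi_k)\,dz-\overline{Q_k}\,d\bar z,\qquad Y_k(0)=0.
\]
The matrix $DY_k$ is symmetric and positive definite away from the free boundary, which meets any segment in finitely many points. Hence $Y_k$ is strictly monotone, and so injective.

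The map $(Y_k,u_k)$ is a conformal harmonic immersion of the closure of $\{u_k>0\}$ in $B_r$, with induced metric $\frac14(1+|\nabla u_k|^2)^2|dz|^2$. Its image is a graph, and it meets the horizontal plane orthogonally because $|\nabla u_k|=1$ on the free boundary. By Schwarz reflection, the union $M_k$ of this graph and its mirror image is a smooth embedded minimal surface.

Away from the nodal set of $v$ we have $u_k\to u$ smoothly. So $\chi_k\to1$ and $D(Y_k,u_k)\to D(Y,u)$ boundedly almost everywhere, and $Y_k\to Y$ uniformly. Choose a disk $B'\Subset Y(B_r)$ centered at the origin. For large $k$ the set $Y_k^{-1}(B')$ is relatively compact in $B_r$, so $M_k\cap(B'\times\R)$ is properly embedded in $B'\times\R$. By dominated convergence, these surfaces converge as varifolds to the sum of the surfaces parametrized by $(Y,\pm|v|)$. This is the sum of the graphs of $f$ and $-f$. \qed

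\appendix

\section{Proof of some properties of the singular solution}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
In a natural coordinate $\zeta=s+it$ we have $(2\partial_\zeta u)^2=1$, that is, $u_t=0$ and $|u_s|=1$ almost everywhere. On a disk or half-disk in the $\zeta$-plane, $u$ is therefore a function of $s$ alone. Being harmonic where positive, this function is affine with slope $\pm1$ on each interval of positivity. Such an interval cannot have zeros at both ends, and the zero set has no interior. So there is at most one zero $s_0$, counting the endpoints, and if there is one then $u=|s-s_0|$. This proves the first assertion and the case $m=0$.

If $m\ge1$, there is a conformal coordinate $\tau$ centered at $x_0$ in which $Q\,dz^2=(d\tau^{(m+2)/2})^2$; see \cite[Section 6]{St}. The function $u$ is constant along each of the $m+2$ rays on which $\Re\tau^{(m+2)/2}=0$, so it vanishes on them. A branch of $\zeta=\pm\tau^{(m+2)/2}$ maps each sector between consecutive rays onto a half-disk in $\{s>0\}$. By the previous paragraph, $u=s$ there.
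\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:leaves}]
By Lemma~\ref{lem:local}, along a leaf the derivative $u_s$ equals $\pm1$, and it changes sign only at zeros of $u$, from $-1$ to $1$. So $u$ has at most one zero on the leaf, the leaf is not closed, and its length is at most $2\max_{\overline B}u$. This also proves (c).

The metric $|Q|^{1/2}|dz|$ is locally comparable to the Euclidean one in $\overline B$ away from the finitely many zeros of $Q$. A leaf has finite length in this metric, so it converges to a point at each end. By maximality that point is a zero of $Q$ or lies on $\partial B$. By the normal form used above, only finitely many leaves end at each zero of $Q$. The leaves are tangent to $\partial B$ at only finitely many points. Otherwise $z^2Q$ would be real on all of $\partial B$ by analyticity, hence constant, hence zero. At most two leaves end at each point of tangency. All remaining leaves are regular, which proves (a).

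A regular leaf extends slightly beyond its endpoints to a simple arc on which $Q\ne0$. A natural coordinate maps a thin neighborhood of this arc conformally onto a neighborhood of a horizontal segment. Transversality and the implicit function theorem then give (b).

By Lemma~\ref{lem:local}, the set $\{u=0\}$ is a locally finite graph in $B_1$ in which every vertex has degree at least two. It contains no cycle, since by the maximum principle $u$ would vanish inside. The set $\Gamma\cap B$ is infinite and each leaf contains at most one of its points, so crossing leaves exist by (a). Let $\ell$ be one of them, and let $x_0$ be the only zero of $u$ on $\overline\ell$. Near $x_0$ the graph is an arc transversal to $\ell$. We follow the graph from $x_0$ in both directions without backtracking. The resulting path is simple, and $\overline B$ meets only finitely many edges, so the path reaches $\partial B$ in both directions. We stop it the first time it does so. It meets $\overline\ell$ only at $x_0$, where it passes from one side to the other. This proves (d).
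\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} H.~W. Alt and L.~A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. \textbf{325} (1981), 105--144.

\bibitem{BSS} G.~R. Baker, P.~G. Saffman, and J.~S. Sheffield, \emph{Structure of a linear array of hollow vortices of finite cross-section}, J. Fluid Mech. \textbf{74} (1976), 469--476.

\bibitem{BS} R. Bartnik and L. Simon, \emph{Spacelike hypersurfaces with prescribed boundary values and mean curvature}, Comm. Math. Phys. \textbf{87} (1982), 131--152.

\bibitem{C} E. Calabi, \emph{Examples of Bernstein problems for some nonlinear equations}, Proc. Sympos. Pure Math. \textbf{15} (1970), 223--230.

\bibitem{FLS} I. Fern\'andez, F.~J. L\'opez, and R. Souam, \emph{The space of complete embedded maximal surfaces with isolated singularities in the 3-dimensional Lorentz--Minkowski space}, Math. Ann. \textbf{332} (2005), 605--643.

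\bibitem{FR} X. Fern\'andez-Real, \emph{Overview and recent progress on the classical Bernoulli free boundary problem}, arXiv:2611.26636.

\bibitem{GMM} J.~A. G\'alvez, A. Mart\'{\i}nez, and P. Mira, \emph{The space of solutions to the Hessian one equation in the finitely punctured plane}, J. Math. Pures Appl. \textbf{84} (2005), 1744--1757.

\bibitem{HHP} L. Hauswirth, F. H\'elein, and F. Pacard, \emph{On an overdetermined elliptic problem}, Pacific J. Math. \textbf{250} (2011), 319--334.

\bibitem{JK} D. Jerison and N. Kamburov, \emph{Structure of one-phase free boundaries in the plane}, Int. Math. Res. Not. (2016), 5922--5987.

\bibitem{J} K. J\"orgens, \emph{\"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$}, Math. Ann. \textbf{127} (1954), 130--134.

\bibitem{KaW} N. Kamburov and K. Wang, \emph{Nondegeneracy for stable solutions to the one-phase free boundary problem}, Math. Ann. \textbf{388} (2024), 2705--2726.

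\bibitem{K} N. Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. \textbf{47} (1997), 95--169.

\bibitem{KW} D. Kriventsov and G.~S. Weiss, \emph{Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries}, Comm. Pure Appl. Math. \textbf{78} (2025); arXiv:2306.10131.

\bibitem{MR} A. Mart\'{\i}nez-Finkelshtein and E.~A. Rakhmanov, \emph{Critical measures, quadratic differentials, and weak limits of zeros of Stieltjes polynomials}, Comm. Math. Phys. \textbf{302} (2011), 53--111.

\bibitem{O} R. Osserman, \emph{A survey of minimal surfaces}, 2nd ed., Dover, New York, 1986.

\bibitem{R} R.~T. Rockafellar, \emph{Convex analysis}, Princeton University Press, Princeton, 1970.

\bibitem{St} K. Strebel, \emph{Quadratic differentials}, Springer, Berlin, 1984.

\bibitem{Str} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. \textbf{160} (1988), 19--64.

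\bibitem{T} M. Traizet, \emph{Classification of the solutions to an overdetermined elliptic problem in the plane}, Geom. Funct. Anal. \textbf{24} (2014), 690--720.

\bibitem{W} G.~S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations \textbf{17} (2003), 311--340.

\end{thebibliography}

\end{document}
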